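\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{lemmaA}{Lemma A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\widehat{\mathcal K}^M}
\newcommand{\ii}{\mathfrak i}
\newcommand{\jj}{\mathfrak j}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\ep}{\varepsilon}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}

\title{Milnor $K$-cohomology of $p$-adic schemes\\ and the restriction of zero-cycles}
\author{Claude}
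\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the $p$-adic restriction conjecture of Kerz--Esnault--Wittenberg for smooth projective schemes over a henselian discrete valuation ring of mixed characteristic $(0,p)$: modulo $p^r$, relative zero-cycles are computed by the Milnor $K$-cohomology of an infinitesimal neighbourhood of the special fibre. As consequences, the $p$-adic cycle class map for one-cycles is bijective over finite and algebraically closed residue fields, and the Albanese kernel of an abelian variety with good reduction over an unramified $p$-adic field is divisible if $p$ is odd. The main ingredient is a local--global principle for function fields of any dimension over a valued field.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}
This article concerns the mod $p$-power Milnor $K$-cohomology of projective schemes over $p$-adic rings. The local theory is due to L\"uders and Morrow \cite{LM}. We show that, in top degree, the global theory depends only on an infinitesimal neighbourhood of the special fibre.

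Throughout, $V$ is a henselian discrete valuation ring with uniformiser $\pi$, residue field $k$, and fraction field $K$ of characteristic zero. For a $V$-scheme $X$ we put $X_s:=X\otimes_VV/\pi^s$, and $\KK_{j,X}$ denotes the Nisnevich sheaf of improved Milnor $K$-groups \cite{Kerz10}. Cohomology is taken in the Nisnevich topology unless marked otherwise.

When $X$ is smooth, the Bloch--Quillen formula of \cite[Corol.~4.4]{LM} allows cycles on $X$ to be restricted to the thickenings $X_s$. Our principal result is that nothing is lost in doing so:

\begin{theorem}\label{thm_KEW}
Assume that $k$ has characteristic $p>0$, and let $e$ be the absolute ramification index of $V$. Let $X$ be a smooth projective $V$-scheme of relative dimension $d$. Then the restriction map
\[\CH^d(X)/p^r\To H^d(X_s,\KK_{d,X_s}/p^r)\]
is an isomorphism for all $r\ge1$ and $s>2re$.
\end{theorem}

This was conjectured, for perfect $k$ and in terms of pro systems over $s$, by Kerz--Esnault--Wittenberg \cite[Conj.~10.1]{KEW}. Surjectivity is due to L\"uders \cite{Lu19,Lu20}; see \cite[Rem.~4.5]{LM}, and \cite[\S3.5]{Lu26} for a recent account of related questions. With coefficients prime to $p$ no thickening is needed, and the result is due to Saito--Sato \cite{SS10} for finite or separably closed $k$, with a simpler proof by Bloch \cite[App.]{EW}, and to \cite{KEW} in general.

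Theorem \ref{thm_KEW} is a special case of a statement in which the special fibre may be arbitrarily singular:

\begin{theorem}\label{thm_general}
Let $X$ be a flat projective $V$-scheme whose generic fibre is smooth of pure dimension $d$. Let $j\ge d$ and $m\ge 1$, and suppose that $\pi^s\in\pi m^2V$. Then
\[H^i(X,\KK_{j,X}/m)\To H^i(X_s,\KK_{j,X_s}/m)\]
is bijective for $i=d$ and surjective for $i=d-1$.
\end{theorem}

We give two arithmetic applications. The first is the $p$-part, in the case of good reduction, of the Saito--Sato theorem on the cycle class map \cite{SS10}. For finite $k$ its surjectivity was proved in \cite{SS14}.

\begin{theorem}\label{thm_cycle}
In the situation of Theorem \ref{thm_KEW}, assume that $k$ is finite or algebraically closed. Then the cycle class map $\CH^d(X)/p^r\to H^{2d}_\et(X,\Z/p^r(d))$ is an isomorphism for all $r\ge1$.
\end{theorem}

The second concerns the group $A_0(X_K)$ of zero-cycle classes of degree zero on the generic fibre.

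\begin{theorem}\label{thm_alb}
Let $k$ be a finite field of odd characteristic and $V=W(k)$. Let $X$ be a smooth projective $V$-scheme with geometrically connected fibres such that $h^0(X_1,\Omega^1)=h^0(X_K,\Omega^1)$. Then the kernel of the Albanese and specialisation maps
\[A_0(X_K)\To\Alb_{X_K}(K)\times\CH_0(X_1)\]
is divisible. In particular, the Albanese kernel of $X_K$ is divisible if $X$ is an abelian scheme or a product of curves.
\end{theorem}

For odd $p$ this proves a conjecture of Gazaki--Hiranouchi \cite{GH}; see Remark \ref{rem_GH}. For a product of two supersingular elliptic curves only partial results were available \cite{DLP}.

All these theorems rest on a local--global principle. For curves over a complete discretely valued field it is essentially a theorem of Harbater--Hartmann--Krashen \cite{HHK}.

\begin{theorem}\label{thm_LG}
Let $L$ be a field of characteristic zero with a henselian valuation of rank one, and $F/L$ a finitely generated extension of transcendence degree $d$. For every prime $\ell$, every $j\in\Z$, and every $n>d$, the map
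\[H^n_\et(F,\mu_\ell^{\otimes j})\To\prod_wH^n_\et(F_w^h,\mu_\ell^{\otimes j})\]
is injective. Here $w$ runs over the valuations of $F$, of any rank, extending that of $L$.
\end{theorem}

We now outline the proofs. Unlike \cite{EW,KEW}, we do not construct an inverse to the restriction map. \'Etale cohomology satisfies proper base change, and it differs from motivic cohomology of weight $j\ge d$ by Galois cohomology groups of function fields in degrees above their dimension. So it is enough to show that these groups can be patched along the special fibre. This follows from a version of Theorem \ref{thm_LG} for open pieces of the special fibre (\S\ref{s_reduction}).

As in \cite{HHK}, the local--global principle in degree $n$ amounts to a factorisation problem in degree $n-1$. Given a function $t$ and a class on the ``circle'' $|t|=1$, one must write the class as a sum of classes extending to $|t|\le1$ and to $|t|\ge1$. The class extends to a thin annulus, where it is a sum of symbols by the norm residue theorem. These symbols have more entries than the dimension of the fibres of $t$. We use this to move them into general position (\S\ref{ss_position}), and then to cut them off by an explicit formula (\S\ref{ss_cutoff}). The new class agrees with the old one at every valuation over the Gauss point of one edge of the annulus, and vanishes at every valuation over that of the other. Induction on the dimension turns these local statements into equalities on the two fibres, and this gives the factorisation (\S\ref{ss_proof}).

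\begin{remark}[Sharpness]
The underlying vanishing theorem, Theorem \ref{thm_vanishing}, fails in weights $j<d$. For $j=1$, $d=2$, and $X$ smooth it would give $\operatorname{Pic}(X)/m\cong\operatorname{Pic}(X_1)/m$ for all $m\in V^\times$, whereas the Picard number can jump under specialisation.
\end{remark}

\section{The vanishing theorem and its reduction to function fields}\label{s_reduction}
Here we formulate the result behind Theorems \ref{thm_KEW}--\ref{thm_cycle} and reduce it to a statement about fields, which is proved in Section \ref{s_fields}.

\subsection{The vanishing theorem}
For a $V$-scheme $X$, let $\ii:X_1\to X$ and $\jj:X_K\to X$ be the inclusions, and let $\ep$ be the projection from the small \'etale site to the small Nisnevich site. For a complex $\mathcal F$ of Nisnevich sheaves there is a fibre sequence
\begin{equation}\label{eq_loc}
R\Gamma(X,\jj_!\jj^*\mathcal F)\To R\Gamma(X,\mathcal F)\To R\Gamma(X_1,\ii^*\mathcal F).
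\end{equation}
Thus the failure of proper base change for $\mathcal F$ depends only on its restriction to the generic fibre, where every nonzero integer is invertible.

\begin{theorem}\label{thm_vanishing}
Let $X$ be a flat projective $V$-scheme whose generic fibre is smooth of pure dimension $d$. For all $m\ge1$ and $j\ge d$,
\[R\Gamma(X,\jj_!\tau^{\le j}R\ep_*\mu_m^{\otimes j})=0\qquad\text{and}\qquad R\Gamma(X,\jj_!\tau^{>j}R\ep_*\mu_m^{\otimes j})=0.\]
\end{theorem}

The two assertions are equivalent. Indeed, the \'etale cohomology of a henselian local ring is that of its closed point, so $R\ep_*$ commutes with $\ii^*$ and with $\jj_!$. Hence $R\Gamma(X,\jj_!R\ep_*\mu_m^{\otimes j})=R\Gamma_\et(X,\jj_!\mu_m^{\otimes j})$, which is zero by proper base change.

We will use the norm residue theorem \cite{Vo11} and its extension by Kerz \cite{Kerz09} to local rings containing an infinite field, which gives
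\begin{equation}\label{eq_BK}
\KK_{j,X_K}/m\cong R^j\ep_*\mu_m^{\otimes j}.
\end{equation}

\begin{lemma}\label{lem_thick}
If $\pi^s\in\pi m^2V$, then $\ii^*\KK_{j,X}/m\to\KK_{j,X_s}/m$ is an isomorphism.
\end{lemma}
\begin{proof}
On stalks this is $\widehat K_j^M(R)/m\to\widehat K_j^M(R/\pi^s)/m$, where $R$ is henselian local and $\pi$ lies in its maximal ideal. Recall from \cite{Kerz10} that $\widehat K_j^M$ is a quotient of $K_j^M$, agrees with it when the residue field is large enough, and has norms for finite \'etale extensions. In particular the map is surjective.

For injectivity we may assume that the residue field is large, by passing to a finite \'etale local extension of degree prime to $m$. The kernel of $K_j^M(R)\to K_j^M(R/\pi^s)$ is generated by symbols with an entry in $1+\pi^sR$, and such an entry is an $m^{\rm th}$ power by Lemma A(iv) of the appendix.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_KEW} and \ref{thm_general}, granting Theorem \ref{thm_vanishing}]
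The spectral sequence with terms
\[E_2^{a,b}=H^a(X,\jj_!R^b\ep_*\mu_m^{\otimes j}),\qquad 0\le b\le j,\]
converges to zero. It is concentrated in the columns $a\le\dim X=d+1$. No differential enters or leaves $E_2^{a,j}$ when $a\ge d$. By \eqref{eq_BK} we deduce that $H^a(X,\jj_!\KK_{j,X_K}/m)=0$ for $a\ge d$. Theorem \ref{thm_general} now follows from \eqref{eq_loc} and Lemma \ref{lem_thick}.

If $X$ is smooth, then $\CH^d(X)/p^r\cong H^d(X,\KK_{d,X}/p^r)$ by \cite[Corol.~4.4]{LM}, and Theorem \ref{thm_KEW} follows. (That corollary is stated for complete $V$. Completeness enters only through \cite[Thm.~1.7]{LM}, where it is unnecessary by \cite[Rem.~1.8]{LM}.)
\end{proof}

\begin{remark}
Theorem \ref{thm_general} gives the conclusion of Theorem \ref{thm_KEW} for any regular, flat, projective $X$ satisfying the Bloch--Quillen formula in codimension $d$. We do not prove that formula beyond the smooth case.
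\end{remark}

\subsection{Reduction to function fields}\label{ss_setup}
Let $A$ be a valuation ring of rank one, not necessarily henselian, whose fraction field $L$ has characteristic zero. Let $\pi$ be a nonzero element of its maximal ideal, and $F/L$ a finitely generated field extension. Fix a prime $\ell$ and put $\Lambda:=\mu_\ell^{\otimes j}$, with $j\in\Z$ arbitrary.

\begin{definition}
For an $A$-subalgebra $R\subseteq F$, let $R^h$ be its henselisation along $\pi$, and set
\[F_R:=F\otimes_RR^h,\qquad H^n(F_R):=H^n_\et(F_R,\Lambda).\]
\end{definition}

One should think of $F_R$ as the meromorphic functions on the region where the elements of $R$ have absolute value at most $1$. Its formal properties are collected in Lemma A. An element $t\in F^\times$ defines a map $\Spec F\to\PP^1_R$. By Lemma A(i) and (iii), the standard cover of $\PP^1_R$ gives a cartesian square
\begin{equation}\label{eq_square}
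\begin{array}{ccc}
R\Gamma_\et(F_R,\Lambda)&\To&R\Gamma_\et(F_{R[t]},\Lambda)\\
\downarrow&&\downarrow\\
R\Gamma_\et(F_{R[1/t]},\Lambda)&\To&R\Gamma_\et(F_{R[t^{\pm1}]},\Lambda).
\end{array}
\end{equation}

\begin{theorem}\label{thm_fields}
Let $n>\operatorname{trdeg}(F/L)$ and let $R\subseteq F$ be an $A$-subalgebra.
\begin{enumerate}
\item For every $t\in F^\times$, the map $H^n(F_R)\to H^n(F_{R[t]})\oplus H^n(F_{R[1/t]})$ is injective.
\item The map $H^n(F_R)\to\prod_OH^n(F_O)$ is injective, where $O$ runs over the valuation rings of $F$ which contain $R$ and have maximal ideal $\sqrt{\pi O}$.
\end{enumerate}
\end{theorem}

For $O$ as in (ii), $F_O$ is the usual henselisation of the valued field $F$. If $A$ is henselian then $F_A=F$, so Theorem \ref{thm_LG} follows from the case $R=A$. Note also that, by (i), the square \eqref{eq_square} remains cartesian after applying $\tau^{\le n}$ for any $n\ge\operatorname{trdeg}(F/L)$.

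In the rest of this section we assume Theorem \ref{thm_fields} and take $A=V$.

\begin{proposition}\label{prop_point}
Let $X$ be a projective $V$-scheme and $\eta:\Spec F\to X$ the inclusion of a point of $X_K$. Let $n\ge\operatorname{trdeg}(F/K)$ and $\mathcal F:=\eta_*\tau^{\le n}R\ep_*\Lambda$. Then $R\Gamma(X,\mathcal F)\to R\Gamma(X_1,\ii^*\mathcal F)$ is an equivalence.
\end{proposition}
\begin{proof}
Put $\Phi(R):=\tau^{\le n}R\Gamma_\et(F_R,\Lambda)$, so that $R\Gamma(X,\mathcal F)=\Phi(V)$. For $U$ \'etale over $X_1$ put $\mathcal P(U):=R\Gamma_\et(U,\ii^*R\eta_*\Lambda)$. Since $\eta_*$ is exact in the Nisnevich topology and $R\ep_*$ commutes with $\ii^*$, the complex $\ii^*\mathcal F$ is the Nisnevich sheafification of $U\mapsto\tau^{\le n}\mathcal P(U)$.

\emph{Step 1: on affines, sheafification is unnecessary.} Let $\Spec B\subseteq X$ be an affine open, and $U$ an affine \'etale $B/\pi$-scheme. Lift $U$ to an \'etale $B$-algebra $B'$. The fibre of $B'$ over $\eta$ is a finite product of finite extensions $F_a$ of $F$; let $R_a$ be the image of $B'$ in $F_a$. By Lemma A,
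\[\mathcal P(U)=\prod_aR\Gamma_\et((F_a)_{R_a},\Lambda).\]
Suppose that $\alpha\in H^{n+1}(\mathcal P(U))$ vanishes Nisnevich locally on $U$. A valuation ring $O\supseteq R_a$ as in Theorem \ref{thm_fields}(ii) has a centre $x\in U$, and $B'\to O^h$ factors through the henselian local ring of $B'$ at $x$. So $\alpha$ vanishes in $H^{n+1}((F_a)_O)$. By that theorem, $\alpha=0$.

It follows that, for every Nisnevich distinguished square of affine \'etale $B/\pi$-schemes, the Mayer--Vietoris boundary map of $\mathcal P$ from degree $n$ to degree $n+1$ is zero. Hence $\tau^{\le n}\mathcal P$ sends these squares to cartesian squares. It therefore satisfies Nisnevich descent on affine \'etale $B/\pi$-schemes, by the affine form of the Morel--Voevodsky excision theorem \cite[App.~B]{SAG}. Thus $R\Gamma(U,\ii^*\mathcal F)=\tau^{\le n}\mathcal P(U)$.

\emph{Step 2: gluing.} We follow Tate's proof of his acyclicity theorem \cite{Tate}. Embed $X$ in a projective space, and let $x_i$, $i\in J$, be those homogeneous coordinates which do not vanish at $\eta$. For $\emptyset\ne I\subseteq J$ put $R_I:=V[x_a/x_i:a\in J,\ i\in I]\subseteq F$. Step 1, applied to the standard affine cover, gives $R\Gamma(X_1,\ii^*\mathcal F)=\operatorname{holim}_I\Phi(R_I)$. For a $V$-subalgebra $R\subseteq F$ set
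\[C(R):=\operatorname{hofib}\big(\Phi(R)\to\operatorname{holim}_I\Phi(R\cdot R_I)\big).\]
We must show that $C(V)=0$. We prove that $C(R)=0$ for all $R$, by induction on the number of pairs $\{a,b\}\subseteq J$ for which $R$ contains neither $x_a/x_b$ nor $x_b/x_a$.

If there is no such pair, then $R\supseteq R_{\{i\}}$ for some $i$. In that case $R\cdot R_I=R\cdot R_{I\cup\{i\}}$ for all $I$, and $C(R)=0$. Otherwise choose such a pair and put $t=x_a/x_b$. The functor $\Phi$ sends the square of rings $R$, $R[t]$, $R[1/t]$, $R[t^{\pm1}]$ to a cartesian square, for every $R$. Hence so does $C$. By induction $C$ vanishes on the last three rings, so $C(R)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_vanishing}, granting Theorem \ref{thm_fields}]
By \eqref{eq_BK}, the map $R^j\ep_*\mu_{m\ell}^{\otimes j}\to R^j\ep_*\mu_\ell^{\otimes j}$ is surjective. So $\tau^{\le j}R\ep_*$ takes the sequence $\mu_m^{\otimes j}\to\mu_{m\ell}^{\otimes j}\to\mu_\ell^{\otimes j}$ to a fibre sequence, and we may assume that $m=\ell$ is prime. It is then enough to show that $R\Gamma(X,\jj_!R^n\ep_*\mu_\ell^{\otimes j})=0$ for every $n>d$.

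The sheaf $R^n\ep_*\mu_\ell^{\otimes j}$ on the smooth scheme $X_K$ has the Bloch--Ogus resolution \cite{BO}, whose $c^{\rm th}$ term is
\[\bigoplus_{\eta\in X_K^{(c)}}\eta_*R^{n-c}\ep_*\mu_\ell^{\otimes j-c}.\]
The residue field of $\eta$ has transcendence degree $d-c\le n-c-1$. So Proposition \ref{prop_point} applies to both $\tau^{\le n-c}$ and $\tau^{\le n-c-1}$. By \eqref{eq_loc}, the functor $R\Gamma(X,\jj_!-)$ therefore kills each summand. It commutes with direct sums because $X$ is Noetherian.
\end{proof}

\section{The function field case}\label{s_fields}
This section proves Theorem \ref{thm_fields}. The first two subsections are elementary calculations with symbols.

\subsection{Symbols in general position}\label{ss_position}
\begin{definition}
Let $L\subseteq E$ be fields. A tuple $(g_1,\dots,g_q)\in(E^\times)^q$ is \emph{admissible over $L$} if, for every valuation of $E$ which is trivial on $L$, at least one $g_i$ is a unit.
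\end{definition}

The proof of the next result uses the subdivision of cones along two-dimensional faces, as in \cite{DCP}, and the additivity of symbols attached to cones, which appears for $q=2$ in \cite{SV}.

\begin{proposition}\label{prop_position}
If $L$ is infinite and $q>\operatorname{trdeg}(E/L)$, then $K_q^M(E)$ is generated by the symbols of admissible tuples.
\end{proposition}
\begin{proof}
Let $N$ be the subgroup which they generate. It contains every symbol having an entry in $L^\times$. Fix $g=(g_1,\dots,g_q)$, and write $g^\chi$ for the monomial with exponent $\chi\in\Z^q$. By hypothesis $P(g)=0$ for some nonzero polynomial $P$ over $L$.

A \emph{move} replaces an ordered basis $(\chi_1,\dots,\chi_q)$ of $\Z^q$ by two bases. For chosen indices $a\ne b$, the first has $\chi_a-\chi_b$ in place of $\chi_a$, and the second has $\chi_b-\chi_a$ in place of $\chi_b$. If a vector has coordinates $(c_i)$, the effect is to replace $c_b$, respectively $c_a$, by $c_a+c_b$.

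Suppose that $\max c_i>0>\min c_i$, and choose $a,b$ attaining these extremes. In both new bases an extreme coordinate is replaced by a number strictly between the extremes. So the pair
\[(\max c_i-\min c_i,\ \text{number of extreme coordinates})\]
decreases lexicographically. After finitely many moves, the coordinates of the vector are therefore all $\ge0$ or all $\le0$ in each resulting basis. Further moves preserve this property.

Start with the $2^q$ bases $(\pm e_1,\dots,\pm e_q)$, and apply this procedure in turn to all differences of exponents of $P$. We obtain a finite family $\mathcal B$ of bases, in each of which the exponents of $P$ are totally ordered coordinatewise. For $(\chi_i)\in\mathcal B$, dividing $P$ by its smallest monomial gives a relation
\[Q(g^{\chi_1},\dots,g^{\chi_q})=0,\qquad Q\in L[T_1,\dots,T_q],\quad Q(0)\ne0.\]

Multiplying the $g_i$ by constants in $L^\times$ changes neither $\{g_1,\dots,g_q\}$ modulo $N$ nor the exponents of $P$. By choosing the constants generally we may arrange that
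\begin{itemize}
\item $g^\chi\ne1$ for each of the finitely many basis vectors $\chi$ met in the procedure;
\item none of the polynomials $Q$ vanishes at a point of $\{0,1\}^q$.
\end{itemize}
For the second condition, note that each value in question is a Laurent polynomial in the constants with constant term $Q(0)\neq0$.

For a basis $\chi=(\chi_i)$ met in the procedure, set
\[\langle\chi\rangle:=\det(\chi)\,\{1-g^{-\chi_1},\dots,1-g^{-\chi_q}\}.\]
Since $(1-g_i^{-1})/(1-g_i)=-g_i^{-1}$, the sum of $\langle\chi\rangle$ over the initial bases is congruent to $(-1)^q\{g_1,\dots,g_q\}$ modulo $N$.

A move does not change the sum modulo $N$. To see this, put $u=g^{-\chi_a}$, $v=g^{-\chi_b}$, $x=1-u$, and $y=1-v$, and work in $K_2^M(E)$ modulo symbols with an entry $-1$. Expanding $\{y/x,(x-y)/x\}=0$ gives $\{x,y\}\equiv\{x-y,y\}+\{x,x-y\}$. As $x-y=v-u$ and $\{v,y\}=\{x,u\}=0$, this reads
\[\{1-u,1-v\}\equiv\{1-u/v,1-v\}+\{1-u,1-v/u\},\]
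which is the required identity.

Finally, $\langle\chi\rangle\in N$ for $\chi\in\mathcal B$. Indeed, suppose that no $1-g^{-\chi_i}$ is a unit for some valuation trivial on $L$. Then every $g^{\chi_i}$ is integral with residue $0$ or $1$. Reducing the relation $Q=0$ gives a zero of $Q$ in $\{0,1\}^q$, a contradiction.
\end{proof}

\begin{lemma}\label{lem_bound}
Let $(g_1,\dots,g_q)$ be admissible over $L$, and fix a valuation of $L$. There exists $c\in L^\times$ such that every extension of the valuation to $E$ satisfies $|c|\le|g_i|\le|c|^{-1}$ for at least one $i$.
\end{lemma}
\begin{proof}
Choose signs and put $h_i=g_i^{\pm1}$. The $h_i$ generate the unit ideal of $L[h_1,\dots,h_q]$, since otherwise they would all lie in the maximal ideal of a valuation ring of $E$ containing $L$. So $1=\sum_{I\ne0}a_Ih^I$ with $a_I\in L$. Take $c$ with $|c|\le1$ and $|ca_I|\le1$, for all $I$ and all choices of signs. Then $|h_i|<|c|$ cannot hold for all $i$.
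\end{proof}

\subsection{Cutting off a symbol}\label{ss_cutoff}
The element $(g+\tau)/(1+\tau)$ is close to $g$ for small $\tau$ and close to $1$ for large $\tau$. It is familiar from weak approximation and, with $\tau$ a power of a coordinate, from Voevodsky's cancellation theorem \cite{Vo10}. The approximation fails near the zeros and poles of $g$. The following recursion corrects this failure by using the other entries of a symbol.

\begin{definition}
Let $E$ be a field and $g_1,\dots,g_q\in E\setminus\{0,\pm1\}$. For $\tau\in E$ define $B(g_1,\dots,g_q;\tau)\in K_q^M(E)$ to be $0$ if $q=0$, and otherwise
\[B(g_1,\dots,g_q;\tau):=\{\varphi\}\cdot B'+\{\psi\}\cdot\big(\{g_2,\dots,g_q\}-B'\big),\]
where the empty symbol is $1$ and
\[\varphi=\frac{g_1(1+\tau)}{1+g_1\tau},\qquad\psi=\frac{g_1+\tau}{1+\tau},\qquad\sigma=\frac{g_1+\tau}{1+g_1\tau},\qquad B'=B(g_2,\dots,g_q;\sigma).\]
\end{definition}

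Since $g_1\ne\pm1$, the map $\tau\mapsto\sigma$ is an automorphism of the projective line. So the definition makes sense for all but finitely many $\tau$, and we tacitly exclude the others.

\begin{proposition}\label{prop_cutoff}
Let $E'\supseteq E$ be a valued field and $\gamma<1$ an element of its value group. Assume that every $x\in E'$ with $|x-1|\le\gamma$ is an $\ell^{\rm th}$ power, and that $\gamma\le|g_i|\le\gamma^{-1}$ for at least one $i$. Then in $K_q^M(E')/\ell$ we have
\[B(g_1,\dots,g_q;\tau)=\begin{cases}\{g_1,\dots,g_q\}&\text{if }|\tau|\le\gamma^{q+1},\\0&\text{if }|\tau|\ge\gamma^{-q-1}.\end{cases}\]
\end{proposition}
\begin{proof}
We use induction on $q$. Write $g=g_1$ and $b'=\{g_2,\dots,g_q\}$, and let $\equiv$ denote equality modulo $\ell^{\rm th}$ powers. Call $\tau$ small or large according to the two cases of the statement. We have
\[\varphi=g\,\frac{1+\tau}{1+g\tau}=\frac{1+\tau^{-1}}{1+(g\tau)^{-1}},\qquad\psi=g\,\frac{1+\tau/g}{1+\tau}=\frac{1+g/\tau}{1+\tau^{-1}}.\]
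Suppose first that $\gamma^q\le|g|\le\gamma^{-q}$, which is automatic if $q=1$. Then $\varphi\equiv\psi\equiv g$ for small $\tau$, and $\varphi\equiv\psi\equiv1$ for large $\tau$. The result follows, whatever the value of $B'$.

Otherwise $g$ is small, meaning $|g|<\gamma^q$, or large, meaning $|g|>\gamma^{-q}$. Then $g_2,\dots,g_q$ satisfy the hypothesis. So $B'=b'$ if $|\sigma|\le\gamma^q$, and $B'=0$ if $|\sigma|\ge\gamma^{-q}$. If $g$ and $\tau$ are both small then $|\sigma|\le\gamma^q$, and inverting either $g$ or $\tau$ inverts $\sigma$. The four cases are therefore as follows:
\[\begin{array}{cc|c|c|c}
g&\tau&B'&B&\\\hline
\text{small}&\text{small}&b'&\{\varphi\}\,b'&\varphi\equiv g\\
\text{large}&\text{small}&0&\{\psi\}\,b'&\psi\equiv g\\
\text{small}&\text{large}&0&\{\psi\}\,b'&\psi\equiv1\\
\text{large}&\text{large}&b'&\{\varphi\}\,b'&\varphi\equiv1
\end{array}\]
In each case $B$ has the asserted value.
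\end{proof}

\subsection{Boundary maps and proof of Theorem \ref{thm_fields}}\label{ss_proof}
We return to the notation of \S\ref{ss_setup}. Let
\[\partial_t:H^{n-1}(F_{R[t^{\pm1}]})\To H^n(F_R)\]
be the boundary map of \eqref{eq_square}. Theorem \ref{thm_fields}(i) asserts that $\partial_t=0$. By construction, $\partial_t$ is the Mayer--Vietoris boundary for the standard cover of $\PP^1_{R/\pi}$, with coefficients in the complex $\mathcal C$ of Lemma A(iii).

If $t$ is transcendental over $L$, let $A(t)\subseteq L(t)$ be the Gauss valuation ring. It is obtained from $A[t]$ by inverting the polynomials having a unit coefficient, and it has the same value group as $A$.

\begin{lemma}\label{lem_Gauss}
Let $\beta\in H^{n-1}(F_{R[t^{\pm1}]})$. Suppose either that $t$ is algebraic over $L$, or that $t$ is transcendental and $\beta$ vanishes in $H^{n-1}(F_{R\cdot A(t)})$. Then $\partial_t\beta=0$.
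\end{lemma}
\begin{proof}
There is a polynomial $f\in A[T]$ with a unit coefficient such that $\beta$ vanishes on the open set $\{Tf(T)\ne0\}$ of $\mathbb A^1_{R/\pi}$. In the first case take $f$ with $f(t)=0$, so that $\mathcal C$ is zero on this open set. In the second case use Lemma A(i).

Since $\Spec A/\pi$ is a point, the zeros of $f$ in $\mathbb A^1_{A/\pi}$ form a finite set of closed points of $\PP^1_{A/\pi}$. Their preimage in $\PP^1_{R/\pi}$ is closed and lies in the chart $\{T\ne\infty\}$. Removing it from the chart $\{T\ne0\}$ gives a refinement of the standard cover by two open sets, and $\beta$ vanishes on their intersection.
\end{proof}

Now let $N\ge1$ and $u:=t^N/\pi$. The ring $R[t,1/u]$ corresponds to the annulus $|\pi|\le|t|^N\le1$. It is contained in $R[t^{\pm1}]$ and in $R[t,u^{\pm1}]$. The latter is integral over $R[u^{\pm1}]$, so by Lemma A(i) both $\partial_t$ and $\partial_u$ may be applied to classes on the annulus.

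\begin{lemma}\label{lem_annulus}
\begin{enumerate}
\item Every class in $H^{n-1}(F_{R[t^{\pm1}]})$ lifts to $H^{n-1}(F_{R[t,\pi/t^N]})$ for some $N$.
\item For $\beta\in H^{n-1}(F_{R[t,1/u]})$ we have $\partial_t\beta=\partial_u\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): The increasing union of the rings $R[t,\pi/t^N]$ contains $\pi R[t^{\pm1}]$. Apply Lemma A(i) and (ii).

(ii): Let $Y\subseteq\PP^1_R\times\PP^1_R$ be defined by $T_1^NU_0=\pi U_1T_0^N$, and put $T=T_1/T_0$, $U=U_1/U_0$. The pair $(t,u)$ is an $F$-point of $Y$. On $Y$ we have $\{T\ne0\}\subseteq\{U\ne0\}$ and $\{U\ne\infty\}\subseteq\{T\ne\infty\}$. So the cover $Y=\{T\ne\infty\}\cup\{U\ne0\}$ is refined by the pullback of the standard cover along either projection to $\PP^1_R$. By proper base change, the boundary maps of these two pullbacks are $\partial_t$ and $\partial_u$.

The intersection $\{T\ne\infty\}\cap\{U\ne0\}$ is affine, and its coordinate ring has image $R[t,1/u]$ in $F$. Thus $\beta$ is a class on this intersection. By naturality of the Mayer--Vietoris sequence, its boundary equals both $\partial_t\beta$ and $\partial_u\beta$.
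\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fields}]
We first show that (i), for all $R$, implies (ii). Let $0\ne\alpha\in H^n(F_R)$. By Lemma A(i) and Zorn's lemma, there is a maximal subalgebra $O\supseteq R$ of $F$ such that $\alpha\ne0$ in $H^n(F_O)$. By (i), $O$ contains $t$ or $1/t$ for each $t\in F^\times$, so it is a valuation ring. The element $\pi$ is not a unit of $O$, since $F_O\ne0$. For the prime $\mathfrak p=\sqrt{\pi O}$ we have $\pi O_{\mathfrak p}\subseteq O$. Hence $O=O_{\mathfrak p}$ by Lemma A(ii) and maximality, as required.

We prove (i) by induction on $d=\operatorname{trdeg}(F/L)$, allowing $A$ to vary. By Lemma \ref{lem_Gauss} we may assume that $t$ is transcendental over $L$; this also settles the case $d=0$. The extension $F(\mu_\ell)/F$ has degree prime to $\ell$, so by a transfer argument we may assume that $\mu_\ell\subseteq F$. Put $q=n-1\ge d$ and identify $\Lambda$ with $\mu_\ell^{\otimes q}$.

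By Lemma \ref{lem_annulus}(i), it suffices to show that $\partial_t\beta=0$ for $\beta\in H^q(F_{R[t,1/u]})$, where $u=t^N/\pi$. The class $\beta$ comes from a finite \'etale $F$-algebra $\widetilde E$ mapping to $F_{R[t,1/u]}$. Each factor field of $\widetilde E$ has transcendence degree $d-1<q$ over $L(t)$. By the norm residue theorem, Proposition \ref{prop_position}, and additivity, we may assume that $\beta$ is given by an admissible symbol $\{g_1,\dots,g_q\}$ over $L(t)$ on one factor $E$, and by zero on the others. After multiplying the $g_i$ by $\ell^{\rm th}$ powers of rational numbers, we may assume that $g_i\ne\pm1$.

Since $L(t)/L(u)$ is finite, the tuple is also admissible over $L(u)$. Apply Lemma \ref{lem_bound} to the valuation rings $A(t)$ and $A(u)$. We obtain $\gamma\in|L^\times|$, with $\gamma\le|\pi\ell^2|$, such that every valuation of $E$ extending either of them satisfies $\gamma\le|g_i|\le\gamma^{-1}$ for some $i$. As $A$ has rank one, we may choose $M$ with $|\pi|^M\le\gamma^{q+1}$. Set
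\[\tau:=(t^Nu)^M,\qquad B:=B(g_1,\dots,g_q;\tau)\in K_q^M(E),\]
increasing $M$ if necessary so that $B$ is defined. Extend $B$ by zero to $\widetilde E$ and regard it as a class in $H^q(F_{R[t,1/u]})$.

Let $O$ be a valuation ring of $F$ with maximal ideal $\sqrt{\pi O}$ which contains either $R\cdot A(t)$ or $R\cdot A(u)$. Then $O$ contains $R[t,1/u]$. It also dominates $A(t)$, respectively $A(u)$, because these have rank one. The map $\widetilde E\to F_O$ factors through one factor field. If this factor is not $E$, then $\beta$ and $B$ both vanish in $H^q(F_O)$. If it is $E$, then Proposition \ref{prop_cutoff} applies to $E'=F_O$, by Lemma A(iv). In either event:
\begin{itemize}
\item if $O\supseteq A(t)$, then $|\tau|=|\pi|^{-M}$, and $B=0$ in $H^q(F_O)$;
\item if $O\supseteq A(u)$, then $|\tau|=|\pi|^M$, and $B=\beta$ in $H^q(F_O)$.
\end{itemize}

Now apply the inductive hypothesis, in the form (ii), over the base rings $A(t)$ and $A(u)$. This is allowed because $q>d-1$. We find that $B$ vanishes in $H^q(F_{R\cdot A(t)})$ and that $\beta-B$ vanishes in $H^q(F_{R\cdot A(u)})$. Lemmas \ref{lem_annulus}(ii) and \ref{lem_Gauss} give
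\[\partial_t\beta=\partial_tB+\partial_u(\beta-B)=0.\qedhere\]
\end{proof}

This completes the proofs of Theorems \ref{thm_vanishing}, \ref{thm_KEW}, \ref{thm_general}, and \ref{thm_LG}.

\section{The $p$-adic cycle class map}
In this section $k$ is perfect of characteristic $p$, and $X$ is smooth and projective over $V$ of relative dimension $d$. We assume $d\ge1$, the case $d=0$ being trivial. Let $\Z/p^r(j)$ be Bloch's cycle complex modulo $p^r$, and $\Z/p^r(j)_\et$ its \'etale sheafification. We recall two results of Geisser \cite{Geisser}:
\begin{enumerate}
\item[(a)] $\Z/p^r(j)\simeq\tau^{\le j}R\ep_*\Z/p^r(j)_\et$, and $H^{2j}(X,\Z/p^r(j))=\CH^j(X)/p^r$.
\item[(b)] $\Z/p^r(j)_\et$ is the fibre of the residue map $\tau^{\le j}R\jj_*\mu_{p^r}^{\otimes j}\to\ii_*W_r\Omega^{j-1}_{X_1,\log}[-j]$.
\end{enumerate}
The cycle class map is the change of topology map. Put $\widetilde\nu_r(j):=R^1\ep_*W_r\Omega^j_{X_1,\log}$.

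\begin{theorem}\label{thm_cone}
For all $j\ge d$ and $r\ge1$ there is a fibre sequence
\[R\Gamma(X,\Z/p^r(j))\To R\Gamma_\et(X,\Z/p^r(j))\To R\Gamma(X_1,\widetilde\nu_r(j))[-j-1].\]
\end{theorem}
\begin{proof}
By (a), the cone of the first map is the cohomology of $\mathcal G:=\tau^{>j}R\ep_*\Z/p^r(j)_\et$. We have $\jj^*\mathcal G=\tau^{>j}R\ep_*\mu_{p^r}^{\otimes j}$. So Theorem \ref{thm_vanishing} and \eqref{eq_loc} give $R\Gamma(X,\mathcal G)\simeq R\Gamma(X_1,\ii^*\mathcal G)$, and it remains to identify $\ii^*\mathcal G$.

By (b) and \cite[Thm.~1.7]{LM}, the complex $\ii^*\Z/p^r(j)_\et$ lies in degrees $\le j$, and its top cohomology is the \'etale sheaf $\ii^*\mathcal K_{j,X}^M/p^r$. The stalks of $R\ep_*$ on $X_1$ are Galois cohomology of fields of characteristic $p$. Hence, on $p$-power torsion sheaves, $R^a\ep_*=0$ for $a>1$ and $R^1\ep_*$ is right exact. It follows that
\[\ii^*\mathcal G\simeq R^1\ep_*(\ii^*\mathcal K_{j,X}^M/p^r)[-j-1].\]

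The sheaf $\ii^*\mathcal K_{j,X}^M/p^r$ surjects onto $\mathcal K_{j,X_1}^M/p^r$, which is $W_r\Omega^j_{X_1,\log}$ by the Bloch--Kato--Gabber theorem (see \cite[Rem.~1.6]{LM}). For large $s$ the kernel is a quotient of $(1+\pi\OO_{X_s})\otimes_\Z(\OO_{X_s}^\times)^{\otimes j-1}$. So it has a finite filtration whose graded pieces are quotients of $\OO_{X_1}$-modules. The functor $R^1\ep_*$ vanishes on $\OO_{X_1}$-modules by Galois descent, hence on this kernel. Thus $\ii^*\mathcal G\simeq\widetilde\nu_r(j)[-j-1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cycle}]
By the Gersten resolution of Gros--Suwa \cite{GS}, the group $H^{d-a}(X_1,\widetilde\nu_r(d))$ is the Kato homology group $KH_a(X_1,\Z/p^r)$. This is the homology of the complex whose term in degree $a$ is the sum of the groups $H^1_\et(k(x),W_r\Omega^a_{\log})$ over the points $x\in X_1$ of dimension $a$. So Theorem \ref{thm_cone} gives an exact sequence
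\[KH_2(X_1,\Z/p^r)\To\CH^d(X)/p^r\To H^{2d}_\et(X,\Z/p^r(d))\To KH_1(X_1,\Z/p^r).\]
If $k$ is algebraically closed, every term of the Kato complex is zero \cite{Suwa}. If $k$ is finite, the outer groups vanish by the known low degree cases of Kato's conjecture: for smooth projective $X_1$ one has $KH_a(X_1,\Z/p^r)=0$ for $1\le a\le4$ by Jannsen--Saito \cite{JS}, extending \cite{Suwa}.
\end{proof}

\begin{remark}
Theorem \ref{thm_cone} also shows that $H^i(X,\Z/p^r(j))\cong H^i_\et(X,\Z/p^r(j))$ for every $i$, provided that $j>d$, or that $j=d$ and $k$ is algebraically closed.
\end{remark}

\section{An application to the Albanese kernel}
Let $X$ be as in Theorem \ref{thm_alb}, of relative dimension $d\ge1$. Put $\rho:=[k:\mathbb F_p]\cdot\dim\Alb_{X_K}$. By Serre duality and our hypothesis, $H^d(X_1,\Omega^{d-1}_{X_1})$ has dimension $\rho$ over $\mathbb F_p$.

The restriction map for $s=1$ is the composite $\CH^d(X)\to\CH_0(X_K)\to\CH_0(X_1)$ modulo $p^r$. Indeed, on Gersten complexes it is given, up to sign, by restricting to $X_K$, multiplying by $\{p\}$, and taking residues along $X_1$.

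\begin{lemma}\label{lem_rank}
For every $r\ge1$, the kernel of $\CH^d(X)/p^r\to\CH_0(X_1)/p^r$ is generated by $\rho$ elements.
\end{lemma}
\begin{proof}
Fix $s>2r$ and let $\mathcal U$ be the kernel of the surjection $\KK_{d,X_s}/p^r\to\KK_{d,X_1}/p^r$. By Theorem \ref{thm_KEW}, the group in question is a quotient of the $\Z/p^r$-module $H^d(X_1,\mathcal U)$. The functor $H^d(X_1,-)$ is right exact and kills sheaves whose generic stalks vanish. So it is enough to show that $H^d(X_1,\mathcal U/p)$ has dimension at most $\rho$.

Let $U^i\subseteq\KK_{d,X_s}$ be the subsheaf generated by symbols with an entry in $1+p^i\OO_{X_s}$. The map $U^1\to\mathcal U$ is surjective on generic stalks, where the residue fields are infinite. Since $p$ is odd we have $1+p^2\OO_{X_s}=(1+p\OO_{X_s})^p$, and so $U^2\subseteq pU^1$. Finally, \cite[Prop.~2.13]{LM} provides a surjection
\[\Omega^{d-1}_{X_1}\To U^1/U^2,\qquad a\,\tfrac{db_1}{b_1}\wedge\dots\wedge\tfrac{db_{d-1}}{b_{d-1}}\mapsto\{1+p\tilde a,\tilde b_1,\dots,\tilde b_{d-1}\}.\]
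Hence $H^d(X_1,\Omega^{d-1}_{X_1})$ surjects onto $H^d(X_1,\mathcal U/p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_alb}]
Let $N$ be the kernel of $\CH^d(X)\to\CH_0(X_1)$. The group $A_0(X_1)$ is finite by Kato--Saito \cite{KS}, so $\CH^d(X)/N$ is finitely generated. Let $\ell$ be a prime, and choose $r$ such that $\ell^{r-1}$ kills the $\ell$-primary torsion of this quotient. Then $N\cap\ell^r\CH^d(X)\subseteq\ell N$. Therefore $N/\ell$ is a subquotient of the kernel of $\CH^d(X)/\ell^r\to\CH_0(X_1)/\ell^r$. For $\ell\ne p$ this kernel is zero \cite[Corol.~0.10]{SS10}, and for $\ell=p$ we apply Lemma \ref{lem_rank}. Thus
\begin{equation}\label{eq_N}
N/\ell=0\quad(\ell\ne p),\qquad\dim_{\mathbb F_p}N/p\le\rho.
\end{equation}

Let $D$ and $I$ be the kernel and image of $N\to\Alb_{X_K}(K)$. The image of $N$ in $A_0(X_K)$ is the kernel of specialisation, which has finite index. The Albanese map has finite cokernel, since the Jacobian of a smooth ample curve surjects onto $\Alb_{X_K}$. So $I$ has finite index in $\Alb_{X_K}(K)$. The latter is the product of $\Z_p^\rho$ and a finite group, and hence so is $I$.

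By \eqref{eq_N} the finite factor of $I$ is trivial. Since $I\cong\Z_p^\rho$ is torsion-free, the sequence
\[0\To D/\ell\To N/\ell\To I/\ell\To0\]
is exact for every prime $\ell$, and \eqref{eq_N} forces $D/\ell=0$. So $D$ is divisible. Its image in $A_0(X_K)$ is the kernel in the statement.

If $X$ is an abelian scheme or a product of curves, the hypothesis on one-forms holds and the Albanese map commutes with specialisation. Moreover $A_0(X_1)\cong\Alb_{X_1}(k)$ by \cite{KS}, because the Picard scheme of $X_1$ is reduced and its N\'eron--Severi group is torsion-free. So the Albanese kernel of $X_K$ specialises to zero, and is therefore divisible.
\end{proof}

\begin{remark}\label{rem_GH}
Gazaki--Hiranouchi \cite{GH} conjecture that the Albanese kernel of $C_1\times\dots\times C_d$ is $p$-divisible when $K/\mathbb Q_p$ is unramified, the curves $C_i$ have rational points, and their Jacobians $J_i$ have good reduction. The curves themselves may have bad reduction. For odd $p$ the conjecture follows from Theorem \ref{thm_alb}; we do not treat $p=2$.

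Indeed, by Raskind--Spiess \cite{RS} this kernel is a sum of Somekawa groups $K(K;J_{i_1},\dots,J_{i_\nu})$ with $\nu\ge2$. Sending a closed point to the symbol of its coordinates defines a homomorphism from $\CH_0(J_{i_1}\times\dots\times J_{i_\nu})$ to such a group, by the defining reciprocity relation. A generator $\{a_1,\dots,a_\nu\}$ is the image of the norm of $([a_1]-[0])\times\dots\times([a_\nu]-[0])$, which lies in the Albanese kernel. So each Somekawa group is a quotient of a divisible group.
\end{remark}

\section*{Appendix: Henselian pairs}
We collect the standard facts on henselisations which were used above. They rest on two results of Gabber. First, whether a pair $(R,I)$ is henselian depends only on the non-unital ring $I$ \cite{Ga92}. Secondly, for a henselian pair, $\Spec R$ and $\Spec R/I$ have the same \'etale cohomology with coefficients in any torsion sheaf \cite{Ga94}.

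\begin{lemmaA}
Keep the notation of \S\ref{ss_setup}, and define $F_R=F\otimes_RR^h$ for any $A$-algebra $R$ mapping to $F$.
\begin{enumerate}
\item $F_R$ is a filtered colimit of finite \'etale $F$-algebras. Both $F_R$ and $H^n(F_R)$ commute with filtered colimits in $R$. If $R\to R'\to F$ with $R\to R'$ integral (for example, surjective), then $F_R=F_{R'}$.
\item If $R\subseteq R'\subseteq F$ and $\pi R'\subseteq R$, then $F_R=F_{R'}$.
\item Let $Y$ be a proper $R$-scheme, $\eta:\Spec F\to Y$ an $R$-morphism, and $\mathcal C$ the restriction of $R\eta_*\Lambda$ to $Y\otimes_RR/\pi$. Then
\[R\Gamma_\et(Y\otimes_RR/\pi,\mathcal C)=R\Gamma_\et(F_R,\Lambda).\]
For $\Spec B\to Y$ \'etale, $R\Gamma_\et(B/\pi,\mathcal C)=R\Gamma_\et(\Spec F\times_Y\Spec B^h,\Lambda)$.
\item If a ring $R$ is henselian along $\pi$, then every element of $1+\pi m^2R$ is an $m^{\rm th}$ power.
\end{enumerate}
\end{lemmaA}
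\begin{proof}
(i): Henselisation is ind-\'etale, and it commutes with filtered colimits and with integral base change.

(ii): The ideal $I=\pi R'$ of $R$ satisfies $I^2\subseteq\pi R\subseteq I$, so $R^h$ is the henselisation of $R$ along $I$. Put $S=R'\otimes_RR^h$. By flatness $IS=I\otimes_RR^h=IR^h$, so $(S,IS)$ is a henselian pair. Moreover $S$ is ind-\'etale over $R'$ and $S/IS=R'/I$. Hence $S=R'^h$.

(iii): The functor $R\eta_*$ commutes with the ind-\'etale base changes $R\to R^h$ and $B\to B^h$. Now apply \cite{Ga94}, together with proper base change for the first formula.

(iv): We have $(1+mx)^m=1+m^2(x+x^2h(x))$ for some $h\in\Z[x]$. For $y\in\pi R$, the equation $x+x^2h(x)=y$ has the simple root $0$ modulo $\pi$, and this root lifts to $R$.
\end{proof}

\end{document}
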